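\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innercustom}{Theorem}
\newenvironment{customtheorem}[1]{\renewcommand\theinnercustom{#1}\innercustom}{\endinnercustom}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{The index of singular moduli and the logarithmic energy of CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}

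\begin{abstract}
We prove that a singular modulus $j$ generates the ring of integers of $\Q(j)$ only when it is rational, and that only finitely many of the fields $\Q(j)$ have a power integral basis. We also give an asymptotic formula, with a power saving, for the index of $\Z[j]$ and for the discriminant of the Hilbert class polynomial. The proofs use supersingular reduction and the spectral expansion of the Green function of the modular curve.
\end{abstract}
\maketitle

\section{Introduction}

This article is concerned with the ring generated by a singular modulus. We decide when it is integrally closed, and we measure how far it is from being so. The second question turns out to be a distribution problem for pairs of CM points. We first recall what is known.

Let $D<0$ be a discriminant, and write $D=df^2$, where $d$ is the discriminant of $K=\Q(\sqrt D)$. Let $\OO_D$ be the order of discriminant $D$, let $h=h(D)$ be its class number, and put $j_D=j(\OO_D)$. This is a real algebraic integer of degree $h$, whose minimal polynomial is the Hilbert class polynomial $H_D$. Every singular modulus is conjugate to some $j_D$. We set
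\[F_D=\Q(j_D),\qquad L_D=K(j_D),\qquad I_D=[\OO_{F_D}:\Z[j_D]].\]
Gross and Zagier \cite{GZ85} found the prime factorization of $I_D$ when $|D|$ is prime, and Dorman \cite{Dor89} extended their formula to composite fundamental discriminants. In these formulas each exponent is a finite sum of ideal counts, from which the size of $I_D$ is not apparent. In a related direction, Bilu, Habegger and K\"uhne \cite{BHK20} proved that no singular modulus is a unit, and Li \cite{Li21} proved the same for differences of singular moduli. The latter result does not by itself give $I_D>1$, because the differences of the conjugates of $j_D$ also account for the ramification of $F_D$.

One can ask, more generally, whether $\OO_{F_D}$ has any single generator. Higher in the tower of class fields of $K$ the answer is often positive. By work of Cassou-Nogu\`es and Taylor \cite{CT87} and of Schertz \cite{Sch89}, values of elliptic functions give power integral bases for large families of ray class fields over the Hilbert class field. Our first two results show that ring class fields behave in the opposite way. No restriction is placed on the conductor $f$.

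\begin{customtheorem}{A}\label{thmA}
We have $\OO_{F_D}=\Z[j_D]$ if and only if $h(D)=1$.
\end{customtheorem}

\begin{customtheorem}{B}\label{thmB}
Let $\varepsilon>0$. For all but finitely many $D$, every algebraic integer $\theta$ with $\Q(\theta)=F_D$ satisfies
\[\log\,[\OO_{F_D}:\Z[\theta]]\geq h(D)^{4/3-\varepsilon}.\]
The same bound holds for $\log\,[\OO_{L_D}:\OO_K[\theta]]$ when $K(\theta)=L_D$. In particular, only finitely many of the extensions $F_D/\Q$ and $L_D/K$ have a power integral basis.
\end{customtheorem}

For $\theta=j_D$ we obtain the true order of magnitude. Let $\chi$ be the quadratic character of $K$, and define
\[\Theta(D)=\frac12\log|D|+\frac{L'}{L}(1,\chi)-\sum_{p^n\|f}\frac{(1-\chi(p))(p^n-1)}{(p-\chi(p))(p-1)p^{n-1}}\log p.\]

\begin{customtheorem}{C}\label{thmC}
There is an absolute constant $\delta>0$ such that
\[\frac{\log|\disc H_D|}{h(D)^2}=12\,\Theta(D)-12\frac{\zeta'(2)}{\zeta(2)}-6+O(|D|^{-\delta}).\]
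The same formula holds with $\disc H_D$ replaced by $I_D^2$.
\end{customtheorem}

\begin{remark}
We do not determine the finite list of fields left open by Theorem \ref{thmB}. The implied constant in Theorem \ref{thmC} is ineffective, since we use Siegel's theorem. The energy estimate behind Theorem \ref{thmC} is a hyperbolic counterpart of the theorem of Bourgain, Rudnick and Sarnak \cite{BRS17} on the electrostatic energy of integer points on spheres.
\end{remark}

\subsection*{Overview of the article}
Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{S reduction}. At a prime that does not split in $K$, the conjugates of a generator have few residues available to them. A power basis can therefore exist only if such primes are large, and in that case there are more reduced quadratic forms than the class number allows.

In Section \ref{S green} we express $\log|\disc H_D|$ through the Green function of the modular curve. This leaves two quantities to be evaluated: the average of $\log(y^6|\Delta|)$ over CM points, and their energy, which is the subject of Theorem \ref{thmC'}. The average is computed in Section \ref{S weyl}, where we also record Duke's bound for Weyl sums \cite{Duk88} and extend it to arbitrary conductors by the method of Clozel and Ullmo \cite{CU04}. In Section \ref{S energy} we expand a smoothed Green function in eigenfunctions of the Laplacian and prove Theorem \ref{thmC'}.

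\section{Reduction of singular moduli}\label{S reduction}

\subsection{Ring class fields}
We use the following classical facts, for which we refer to \cite{Cox13}. The field $L_D$ is the ring class field of $\OO_D$. It is Galois over $\Q$, abelian of degree $h$ over $K$, and its conductor over $K$ divides $f$. If $\left(\frac Dp\right)=-1$, then $p\OO_K$ splits completely in $L_D$. Moreover $F_D=L_D\cap\R$, so that $F_{dc^2}\subseteq F_D$ whenever $c\mid f$. Finally, genus theory shows that the number $\omega(D)$ of primes dividing $D$ is at most $\log_2h+2$.

\begin{lemma}\label{forms}
Let $1\leq a<\sqrt{|D|}/2$ be an integer such that $\left(\frac Dp\right)=1$ for every prime $p\mid a$. Then there are $2^{\omega(a)}$ reduced primitive forms of discriminant $D$ with first coefficient $a$.
\end{lemma}

\begin{proof}
The congruence $b^2\equiv D\pmod{4a}$ has $2^{\omega(a)}$ solutions with $-a<b\leq a$. Each gives a form $(a,b,c)$ with $c\geq|D|/4a>a$. It is primitive because $\gcd(a,D)=1$.
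\end{proof}

\subsection{Supersingular reduction}
If $p$ does not split in $K$, then by Deuring's theorem \cite[Chapter 13]{Lan87} every root of $H_D$ in $\overline{\F}_p$ is a supersingular invariant. The number $s_p$ of supersingular invariants satisfies
\begin{equation}\label{sp}
s_p\leq\frac{p+13}{12},
\end{equation}
and for $p\leq5$ the only one is $0$.

\begin{lemma}\label{dedekind}
Suppose that $I_D=1$, and let $p$ be a prime that does not split in $K$.
\begin{enumerate}
\item We have $h(d)\leq2s_p$.
\item If $p\leq5$ and $h\geq2$, then $p\OO_{F_D}=\pp^h$ for a prime $\pp$ with $v_\pp(j_D)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Dedekind's theorem, the primes of $F_D$ above $p$ correspond to the distinct irreducible factors of $H_D$ modulo $p$. The sum of their residue degrees is therefore the number of distinct roots of $H_D$ in $\overline{\F}_p$, which is at most $s_p$. This sum does not increase when we pass to the subfield $F_d$. As $L_d/K$ is unramified, all ramification indices of $F_d/\Q$ are at most $2$, so the sum for $F_d$ is at least $h(d)/2$. This proves (1).

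For $p\leq5$ we have $H_D\equiv X^h\pmod p$. Hence $p\OO_{F_D}=\pp^h$ with $\pp=(p,j_D)$. Since $p\in\pp^2$, we must have $j_D\notin\pp^2$.
\end{proof}

The next lemma is well known.

\begin{lemma}\label{cube}
If $d\neq-3$, then $3\mid v_\PP(j_D)$ for every prime $\PP$ of $L_D$.
\end{lemma}

\begin{proof}
Let $E/L_D$ be an elliptic curve with invariant $j_D$. Its endomorphisms are defined over $L_D$, because $K\subseteq L_D$. By \cite[Theorem 6]{ST68}, the inertia group at $\PP$ acts on the $\ell$-adic Tate module, for $\PP\nmid\ell$, through the roots of unity of $K$. These form a group of order dividing $4$. Thus $E$ acquires good reduction over a local extension whose ramification index divides $4$. Over that extension $j_D=c_4^3/\Delta_E$ with $\Delta_E$ a unit, so $3\mid4v_\PP(j_D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
There is nothing to prove if $h=1$. Assume that $h\geq2$ and $I_D=1$.

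Suppose first that $d=-3$. The primes $2$ and $5$ are inert in $K$, so both are totally ramified in $F_D$ by Lemma \ref{dedekind}. The ramification at $5$ forces $5\mid f$. But then $F_D$ contains the quadratic field $F_{-75}$, which is unramified at $2$. This is a contradiction.

Now let $d\neq-3$. If a prime $p\leq5$ did not split in $K$, Lemma \ref{dedekind} would give $v_\PP(j_D)\in\{1,2\}$ for the primes $\PP$ of $L_D$ above $p$, contrary to Lemma \ref{cube}. Hence $2$, $3$ and $5$ split in $K$. This means that $d\equiv1\pmod{24}$ and $d\equiv\pm1\pmod5$, so $|d|\geq71$. Put $h_0=h(d)$. Lemma \ref{forms}, applied to $d$ with $a=1,2,3,4$, shows that $h_0\geq7$.

Set $y=6h_0-14$. For $p\leq y$ we have $2s_p<h_0$ by \eqref{sp}, so $p$ splits in $K$ by Lemma \ref{dedekind}. Consequently $\chi(n)=1$ for $1\leq n\leq y$, and in particular $|d|>y$. We claim that $|d|>y^2$. Otherwise $|d|=by+c$ with $1\leq b\leq y$ and $0\leq c<y$. Then $\chi(c)=\chi(-by)=-1$, whereas $\chi(c)\in\{0,1\}$.

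We may therefore apply Lemma \ref{forms} to $d$ and every $a\leq y/2=3h_0-7$. It gives
\[h_0\geq1+2(3h_0-8)=6h_0-15.\]
Thus $h_0\leq3$, a contradiction.
\end{proof}

\subsection{Small inert primes}
We need the bound of Burgess and Vinogradov for general moduli, in the following form, which is contained in \cite[Theorem 1.1]{Pol17}. For every $\eta>0$, every sufficiently large $m$, and every non-principal quadratic character modulo $m$, there is a prime $p\leq m^{1/(4\sqrt e)+\eta}$ at which the character equals $-1$. Note that $1/(4\sqrt e)<1/6$.

\begin{proposition}\label{inert}
Let $\eta>0$. If $h$ is large enough in terms of $\eta$, there is a prime $p\leq h^{1/3+\eta}$ with $\left(\frac Dp\right)=-1$.
\end{proposition}

\begin{proof}
Put $y=h^{1/3+\eta}$. If $y^3\geq\sqrt{|D|}/2$, then $y\geq|D|^{1/6}/2$, and we apply the bound above to the character $\left(\frac D\cdot\right)$ modulo $|D|$.

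Suppose that $y^3<\sqrt{|D|}/2$ and that no such prime exists. Then at least $\pi(y)-\log_2h-2$ primes $p\leq y$ satisfy $\left(\frac Dp\right)=1$. Applying Lemma \ref{forms} to the products of three of them, we find $h\gg(y/\log y)^3$. This is false for large $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $\varepsilon<1/3$. Since $h(D)\to\infty$, Proposition \ref{inert} applies with $\eta=\varepsilon/3$ to all but finitely many $D$. Let $p$ be the prime it provides, and let $\PP$ be a prime of $L_D$ above $p$. Then $\PP$ is unramified over $\Q$, and its residue field is $\F_{p^2}$.

Let $\theta_1,\dots,\theta_h\in\OO_{L_D}$ be the conjugates of $\theta$, over $\Q$ in the first case and over $K$ in the second. They fall into at most $p^2$ classes modulo $\PP$. By the Cauchy--Schwarz inequality,
\[v_\PP\Bigl(\prod_{i\neq k}(\theta_i-\theta_k)\Bigr)\geq\frac{h^2}{p^2}-h\geq h^{4/3-2\eta}-h.\]
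The product on the left generates the discriminant of the extension times the square of the index ideal of $\theta$. The first factor is prime to $p$, and the absolute norm of the index ideal is the index. Hence the logarithm of the index is at least $\frac12(h^{4/3-2\eta}-h)\log p$, which exceeds $h^{4/3-\varepsilon}$ for large $h$.
\end{proof}

\section{The Green function of the modular curve}\label{S green}

\subsection{Definition and mean value}
Let $\Gamma=\mathrm{PSL}_2(\Z)$ and $Y=\Gamma\backslash\HH$. We write $z=x+iy$ and $dA=y^{-2}dx\,dy$, so that $Y$ has area $\pi/3$. Let $\LL=-y^2(\partial_x^2+\partial_y^2)$, and let $Y_T$ be the part of the standard fundamental domain where $y\leq T$. With $\Delta$ the normalized cusp form of weight $12$, put
\[\psi(z)=-\log\bigl(y^6|\Delta(z)|\bigr),\qquad G(z,w)=\psi(z)+\psi(w)-\log|j(z)-j(w)|.\]
Both functions are $\Gamma$-invariant. As distributions in $z\in\HH$,
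\begin{equation}\label{laplace}
\LL\psi=-6,\qquad\LL G(\cdot,w)=2\pi\sum_{\gamma\in\Gamma}\delta_{\gamma w}-6.
\end{equation}
For fixed $w$ and $y\to\infty$, we have
\begin{equation}\label{cusp}
\psi(z)=2\pi y-6\log y+O(e^{-2\pi y}),\qquad G(z,w)=\psi(w)-6\log y+O_w(e^{-2\pi y}),
\end{equation}
and these expansions may be differentiated.

Let $E(z,s)$ be the Eisenstein series of $\Gamma$, with constant term $y^s+\varphi(s)y^{1-s}$. Kronecker's limit formula reads
\begin{equation}\label{kronecker}
E(z,s)=\frac3\pi\Bigl(\frac1{s-1}+\kappa+\frac{\psi(z)}6\Bigr)+O(s-1),\qquad\kappa=2\gamma_0-2\log2-2\frac{\zeta'(2)}{\zeta(2)},
\end{equation}
where $\gamma_0$ is Euler's constant. The following lemma is a case of Rohrlich's modular Jensen formula \cite{Roh84}. We include the computation in order to fix the constant.

\begin{lemma}\label{mean}
For every $w$, we have $\frac3\pi\int_YG(z,w)\,dA(z)=6(1-\kappa)$.
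\end{lemma}

\begin{proof}
Since $\LL E=s(1-s)E$, Green's formula gives
\begin{equation}\label{truncated}
\int_{Y_T}E(z,s)\,dA=\frac{T^{s-1}}{s-1}-\varphi(s)\frac{T^{-s}}s.
\end{equation}
The area of $Y_T$ is $\pi/3-1/T$. Comparing the constant terms at $s=1$ by means of \eqref{kronecker}, we get
\[\int_{Y_T}\psi\,dA=2\pi(\log T-\kappa)+o(1).\]
Next apply Green's formula to $G\LL\psi-\psi\LL G$ on $Y_T$. By \eqref{laplace} and \eqref{cusp},
\begin{align*}
-6\int_{Y_T}G\,dA-2\pi\psi(w)+6\int_{Y_T}\psi\,dA&=-\int_0^1\bigl(G\,\partial_y\psi-\psi\,\partial_yG\bigr)\big|_{y=T}\,dx\\
&=12\pi\log T-2\pi\psi(w)-12\pi+o(1).
\end{align*}
The last two displays yield $\int_YG\,dA=2\pi(1-\kappa)$.
\end{proof}

We put $G_0=G-6(1-\kappa)$. This is the Green function of mean zero.

\subsection{The energy of CM points}
Let $\Lambda_D\subseteq Y$ be the set of the $h$ CM points of discriminant $D$, and let
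\[\Psi(D)=\frac1h\sum_{z\in\Lambda_D}\psi(z).\]
The roots of $H_D$ are the numbers $j(z)$ with $z\in\Lambda_D$. The definition of $G_0$ therefore gives
\begin{equation}\label{decomposition}
\log|\disc H_D|=h(h-1)\bigl(2\Psi(D)-6+6\kappa\bigr)-\sum_{\substack{z,w\in\Lambda_D\\z\neq w}}G_0(z,w).
\end{equation}
The analytic content of Theorem \ref{thmC} is the following estimate.

\begin{customtheorem}{C$'$}\label{thmC'}
There is an absolute constant $\delta>0$ such that
\[\sum_{\substack{z,w\in\Lambda_D\\z\neq w}}G_0(z,w)\ll h^2|D|^{-\delta}.\]
\end{customtheorem}

From now on we use freely the bounds $h=|D|^{1/2+o(1)}$ and $|\Theta(D)|\leq|D|^{o(1)}$, both of which follow from Siegel's theorem.

\section{Weyl sums}\label{S weyl}

We denote by $\int\cdots du$ the sum over an orthonormal basis of Hecke--Maass cusp forms $u$, plus $\frac1{4\pi}\int_\R\cdots dt$ taken over $u=E(\cdot,\frac12+it)$. The eigenvalue of $u$ is $\lambda_u=\frac14+t_u^2$, with $t_u$ real. For any function $u$ on $Y$, define
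\[W_D(u)=\frac2{\#\OO_D^\times}\sum_{z\in\Lambda_D}u(z).\]

\subsection{Fundamental discriminants}
Hecke's formula states that
\begin{equation}\label{hecke}
W_d(E(\cdot,s))=\Bigl(\frac{\sqrt{|d|}}2\Bigr)^s\frac{\zeta(s)L(s,\chi)}{\zeta(2s)}.
\end{equation}
The deep input is Duke's estimate \cite{Duk88}; see also \cite{HM06} for a version with polynomial dependence on the eigenvalue. There are absolute constants $B,\delta_0>0$ such that every $u$ in the spectrum above satisfies
\begin{equation}\label{duke}
W_d(u)\ll(1+|t_u|)^B|d|^{1/2-\delta_0}.
\end{equation}

\subsection{General discriminants}
Let $T_n$ be the Hecke operator that sums over the sublattices of index $n$, and let $R=1*\chi$ count the ideals of $\OO_K$ of given norm. By \cite[Proposition 4.2.1]{Zha01} (see also \cite{CU04}),
\[W_d(T_nu)=\sum_{c\mid n}R(n/c)\,W_{dc^2}(u).\]
If $T_nu=a(n)u$ for all $n$, Dirichlet inversion gives
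\begin{equation}\label{conductor}
W_D(u)=m(f)\,W_d(u),\qquad m=a*R^{-1}.
\end{equation}

\begin{proposition}\label{weyl}
There is $\delta_1>0$ such that $W_D(u)\ll(1+|t_u|)^B|D|^{1/2-\delta_1}$ for every $D$ and every $u$ in the spectrum.
\end{proposition}

\begin{proof}
We have $|R^{-1}(n)|\leq n^{o(1)}$. Moreover $|a(n)|\leq n^{3/4+o(1)}$ uniformly in $u$; a stronger bound is proved in \cite[Appendix 2]{Kim03}. Thus $|m(f)|\leq f^{3/4+o(1)}$. By \eqref{duke} and \eqref{conductor}, we may take $\delta_1=\min(\delta_0,1/9)$.
\end{proof}

The same relation gives the Chowla--Selberg formula for orders, due to Nakkajima and Taguchi \cite{NT91}.

\begin{proposition}\label{average}
We have $\Psi(D)=6\bigl(\Theta(D)+\log2-\gamma_0\bigr)$.
\end{proposition}

\begin{proof}
For $u=E(\cdot,s)$ we have $a(n)=\sum_{bc=n}b^sc^{1-s}$. The function $m=m_s$ of \eqref{conductor} is then multiplicative, with
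\[\sum_{n\geq0}m_s(p^n)X^n=\frac{(1-X)(1-\chi(p)X)}{(1-p^sX)(1-p^{1-s}X)}.\]
At $s=1$ this gives $m_1(p^n)=p^{n-1}(p-\chi(p))$ for $n\geq1$. The derivative of the right side at $s=1$ is
\[\frac{1-\chi(p)X}{1-pX}\Bigl(\frac{pX}{1-pX}-\frac X{1-X}\Bigr)\log p,\]
and its coefficient of $X^n$ is
\[\Bigl(n\,m_1(p^n)-(1-\chi(p))\frac{p^n-1}{p-1}\Bigr)\log p.\]
By \eqref{hecke} and \eqref{conductor}, the logarithmic derivative of $(s-1)W_D(E(\cdot,s))$ at $s=1$ therefore equals
\[\Theta(D)-\log2+\gamma_0-2\frac{\zeta'(2)}{\zeta(2)}.\]
By \eqref{kronecker}, it also equals $\kappa+\Psi(D)/6$.
\end{proof}

\section{Spectral decomposition of the energy}\label{S energy}

\subsection{Smoothing the Green function}
Fix a smooth function $\rho\geq0$ on $[0,\infty)$ that equals $1$ on $[0,1/2]$ and has support in $[0,1)$. For $0<r\leq1$, let
\[k_r(z,w)=c_r\,\rho\bigl(\dist(z,w)/r\bigr),\]
where $c_r\asymp r^{-2}$ is chosen so that $\int_\HH k_r(z,w)\,dA(w)=1$. The $L^1$-norm of $\LL^Nk_r$ is $O_N(r^{-2N})$. Hence the Selberg transform of $k_r$ satisfies
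\begin{equation}\label{decay}
\widehat k_r(t)\ll_N(1+r|t|)^{-N}\qquad(t\in\R,\ N\geq0).
\end{equation}
Define
\[K_r(z,w)=\sum_{\gamma\in\Gamma}k_r(z,\gamma w),\qquad G_r(z,w)=\int_\HH k_r(z,z')\,G_0(z',w)\,dA(z').\]

\begin{lemma}\label{expansion}
We have
\[K_r(z,w)=\frac3\pi+\int\widehat k_r(t_u)\,u(z)\overline{u(w)}\,du,\qquad G_r(z,w)=2\pi\int\frac{\widehat k_r(t_u)}{\lambda_u}\,u(z)\overline{u(w)}\,du.\]
\end{lemma}

\begin{proof}
The first identity is the spectral expansion of an automorphic kernel \cite[Chapter 7]{Iwa02}. For the second, note that $G_0(\cdot,w)$ lies in $L^2(Y)$ by \eqref{cusp}, and is orthogonal to the constants by Lemma \ref{mean}. Every $u$ in the spectrum has integral zero; for Eisenstein series this follows from \eqref{truncated}. Apply Green's formula to $G_0(\cdot,w)$ and $\overline u$ on $Y_T$. The boundary term is $O_{u,w}(T^{-1/2}\log T)$, so \eqref{laplace} gives
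\[\lambda_u\langle G_0(\cdot,w),u\rangle=2\pi\,\overline{u(w)}.\]
Since $G_r(z,w)=\langle G_0(\cdot,w),K_r(\cdot,z)\rangle$, Parseval's identity finishes the proof.
\end{proof}

\begin{lemma}\label{comparison}
Let $r\leq1/2$, and let $z,w$ be distinct points of $\Lambda_D$. Then
\[G_0(z,w)-G_r(z,w)\ll r^2\bigl(1+K_{2r}(z,w)\log|D|\bigr).\]
\end{lemma}

\begin{proof}
Lift $z$ and $w$ to $\HH$, and put $g(\tau)=-\log\tanh(\tau/2)$. For $w'\in\HH$ we have $\LL g(\dist(\cdot,w'))=2\pi\delta_{w'}$. The mean of $g(\dist(\cdot,w'))$ over the circle of radius $\tau$ about $z$ is $g(\max(\tau,\dist(z,w')))$.

By \eqref{laplace}, on the disc of radius $r$ about $z$ we can write
\[G_0(\cdot,w)=\sum_{\dist(z,\gamma w)\leq r}g(\dist(\cdot,\gamma w))+\phi,\qquad\LL\phi=-6.\]
The mean of $\phi$ over the circle of radius $\tau$ is $\phi(z)+12\log\cosh(\tau/2)$. As $g$ is positive and decreasing, we conclude that
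\[|G_0(z,w)-G_r(z,w)|\leq\sum_{\dist(z,\gamma w)\leq r}g(\dist(z,\gamma w))+O(r^2).\]
The number of terms in this sum is $O(r^2K_{2r}(z,w))$, because $k_{2r}\gg r^{-2}$ at distance at most $r$. If $z$ and $\gamma w$ correspond to the forms $(a,b,c)$ and $(a',b',c')$, then
\[\cosh\dist(z,\gamma w)=\frac{2ac'+2a'c-bb'}{|D|}.\]
The two points are distinct, so this number is at least $1+1/|D|$. Each term of the sum is therefore $O(\log|D|)$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thmC'}]
We may assume that $|D|$ is large. Take $r=|D|^{-\eta}$ with $\eta=\delta_1/(2B+2)$. Weyl's law gives $\int_{|t_u|\leq T}du\ll T^2$ for $T\geq1$. Together with \eqref{decay} and Proposition \ref{weyl}, this yields
\[\int\bigl(|\widehat k_r(t_u)|+|\widehat k_{2r}(t_u)|\bigr)\,|W_D(u)|^2\,du\ll r^{-2B-2}|D|^{1-2\delta_1}=|D|^{1-\delta_1}.\]
Summing the identities of Lemma \ref{expansion} over all pairs of CM points, we obtain
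\begin{equation}\label{allpairs}
\sum_{z,w\in\Lambda_D}K_{2r}(z,w)\ll h^2,\qquad\sum_{z,w\in\Lambda_D}G_r(z,w)\ll|D|^{1-\delta_1}.
\end{equation}

It remains to remove the diagonal. For $z$ in the standard fundamental domain and $T\geq1$, \cite[Proposition 7.2]{Iwa02} states that
\[\int_{|t_u|\leq T}|u(z)|^2\,du\ll T^2+Ty.\]
A dyadic decomposition in Lemma \ref{expansion} then gives $G_r(z,z)\ll y+\log(1/r)$. By \eqref{cusp} we have $y\leq\psi(z)+O(1)$ on the fundamental domain. Hence Proposition \ref{average} implies
\begin{equation}\label{diagonal}
\sum_{z\in\Lambda_D}|G_r(z,z)|\leq h|D|^{o(1)}.
\end{equation}
Combining Lemma \ref{comparison} with \eqref{allpairs} and \eqref{diagonal}, we arrive at
\[\sum_{\substack{z,w\in\Lambda_D\\z\neq w}}G_0(z,w)\ll|D|^{1-\delta_1}+h|D|^{o(1)}+h^2|D|^{-2\eta}\log|D|.\]
The theorem follows for any $\delta<\min(\delta_1,2\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
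By Proposition \ref{average} and the value of $\kappa$,
\[2\Psi(D)-6+6\kappa=12\,\Theta(D)-12\frac{\zeta'(2)}{\zeta(2)}-6.\]
The first assertion now follows from \eqref{decomposition} and Theorem \ref{thmC'}, since replacing $h(h-1)$ by $h^2$ changes $h^{-2}\log|\disc H_D|$ by at most $|D|^{-1/2+o(1)}$.

For the second assertion, recall that $\disc H_D=I_D^2\,\disc F_D$. Every character of $\mathrm{Gal}(L_D/K)$ has conductor dividing $f$, so the conductor-discriminant formula gives
\[|\disc F_D|^2\leq|\disc L_D|\leq|d|^hf^{2h}=|D|^h.\]
Thus $\log|\disc F_D|=O(h\log|D|)$, which is absorbed by the error term.
\end{proof}

\end{document}
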